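\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\lk}{lk}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\can}{\mathrm{can}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Universality of Split Symplectic Monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

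\begin{document}

\begin{abstract}
Every finitely presented group splits off the symplectic mapping class group of some closed simply connected symplectic four-manifold, as the monodromy of a family whose smooth monodromy is trivial. Consequently there is one such manifold whose symplectic mapping class group contains all finitely presented groups, and on which isotopy of symplectomorphisms is undecidable. The splitting comes from a non-abelian refinement of Taubes' count of holomorphic tori.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $(X,\omega)$ be a closed symplectic manifold, and let $\cX\to B$ be a bundle with fibre $X$ and structure group $\Symp(X,\omega)$. Its monodromy
\[
\rho\colon\ \pi_1(B)\to\pi_0\Symp(X,\omega)
\]
is said to \emph{split} if it has a left inverse. Keating, Smith and Wemyss \cite{KSW} prove splitting for several families whose monodromy groups are braid groups or their relatives, and ask how general the phenomenon is. Behind this lies the question of which groups can appear in $\pi_0\Symp(X,\omega)$ at all. We show that there is no restriction, even when $X$ is simply connected and four-dimensional.

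\begin{thm}\label{thm:main}
Let $G$ be a finitely presented group. There is a closed simply connected symplectic four-manifold $(X,\omega)$, and a locally Hamiltonian bundle with fibre $(X,\omega)$ over a closed manifold with fundamental group $G$, such that
\begin{enumerate}
\item the monodromy $\rho\colon G\to\pi_0\Symp(X,\omega)$ splits;
\item the composite $G\to\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)$ is trivial.
\end{enumerate}
\end{thm}

Higman \cite{Higman} constructed a finitely presented group which contains every recursively presented group. Taking that for $G$, and recalling that some finitely presented groups have unsolvable word problem, one obtains the following.

\begin{cor}\label{cor:universal}
There is a closed simply connected symplectic four-manifold $(X,\omega)$ for which the kernel of $\pi_0\Symp(X,\omega)\to\pi_0\Diff(X)$ contains every finitely presented group. It has symplectomorphisms $\phi_1,\dots,\phi_n$, all smoothly isotopic to the identity, such that no algorithm decides which words in the $\phi_i^{\pm1}$ are symplectically isotopic to the identity.
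\end{cor}

Nothing like this happens in the classical categories. The smooth mapping class group of a closed simply connected manifold of high dimension is arithmetic up to finite kernel and finite index \cite{Sullivan}. So is the topological mapping class group of a closed simply connected four-manifold \cite{Quinn}. Smith \cite[Section~2]{Smith} has proposed testing symplectic mapping class groups against the familiar properties of mapping class groups of surfaces. Among these are the Tits alternative, residual finiteness, finite rational cohomological dimension, the absence of divisible elements, and torsion-freeness of the Torelli group. All five fail for the manifold of Corollary~\ref{cor:universal}.

Earlier work on smoothly trivial symplectomorphisms of four-manifolds began with Seidel's squared Dehn twists \cite{Seidel:lectures}. It has produced sphere braid groups for rational surfaces \cite{LLW}, and infinitely generated groups for $K3$ surfaces \cite{Sheridan-Smith,Smirnov:K3} and for blown-up tori \cite{Smirnov:tori}. Closest to the present paper are the elliptic twists of Shevchishin and Smirnov \cite{Shevchishin-Smirnov}, obtained by moving the centre of a blow-up around a symplectic torus of square zero. Our symplectomorphisms arise from the same motion. What is new is a way of determining all the relations among them. Seidel \cite[Section~6]{Seidel:bias} had earlier hidden a fundamental group inside a simply connected Liouville domain, by a different mechanism, to prove undecidability for the classification of such domains.

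Here is the idea. We build a simply connected manifold containing disjoint symplectic tori $D_j$, of the least possible area, whose complement has fundamental group $\Gamma=G*\bZ*\bZ$. We then blow up a ball which travels around that complement. The tori persist homologically for every tame almost complex structure $J$. They do not persist individually: as $J$ varies, holomorphic tori are born and die in pairs, and the fundamental group of their complement changes. We arrange that the image in $\Gamma$ of the meridian of a torus is dictated by the image of its longitudes. A homomorphism to $\Gamma$ which obeys this rule extends uniquely through births and deaths. Such homomorphisms therefore form a set which is independent of $J$, and the action of $\pi_0\Symp(X,\omega)$ on that set gives the splitting.

\begin{rmk}
Our families are symplectic, and are not claimed to come from algebraic geometry. The proof uses neither Fukaya categories nor gauge theory. All the holomorphic curves that we count are simple, so classical transversality suffices.
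\end{rmk}

\textbf{Outline of the paper.}
\begin{enumerate}
\item Section~\ref{sec:weights} contains the group theory, including the rule for meridians.
\item Sections~\ref{sec:colourings} and~\ref{sec:nodal} construct the set on which symplectic mapping classes act. The former deals with births and deaths of tori, and the latter with their nodal degenerations.
\item Section~\ref{sec:block} builds an open manifold with exactly one holomorphic curve of area one.
\item Section~\ref{sec:family} assembles the family and proves Theorem~\ref{thm:main}.
\item Section~\ref{sec:questions} records some questions.
\end{enumerate}

\section{Weights on a free product}\label{sec:weights}

Fix a finitely presented group $G$, and a finite set of non-trivial elements which generate it. Let $\bF$ be the free group on $a,b$, and put $\Gamma=G*\bF$. This has trivial centre. Let $\alpha\colon\Gamma\to\bZ^2$ be the homomorphism which kills $G$ and sends $a,b$ to the standard basis.

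The following elements of $\Gamma$ will be called \emph{principal}:
\begin{equation}\label{eqn:principal}
a,\qquad b,\qquad ab,\qquad ab^7,\qquad g\,a^{\pm1}b^{\pm n}.
\end{equation}
There are four elements of the last kind for each generator $g$, one for each choice of signs, and every one of them uses a different integer $n\geq8$. Give the principal elements distinct prime \emph{exponents} $\geq5$, that of $b$ being $7$.

\begin{lem}\label{lem:list}
One can add elements with exponents $2$ and $3$ to obtain a list $h_1,\dots,h_r$, with exponents $k_1,\dots,k_r$, such that
\begin{enumerate}
\item the vectors $\alpha(h_j)$ are primitive and pairwise linearly independent;
\item the elements $h_j^{k_j}$ normally generate $\Gamma$;
\item $\sum_j k_j[h_j]=0$ in $H_1(\Gamma;\bZ)$.
\end{enumerate}
\end{lem}

\begin{proof}
The principal elements satisfy (1). They also satisfy (2). Indeed, in the quotient by their powers $b^7=1$, so $a=ab^7$ is killed by two different primes and is trivial. The same reasoning then applies to $b=ab$, and finally to each $g$.

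Write $-\sum k_j[h_j]=2c+3c'$, where the sum is over principal elements. We may replace $(c,c')$ by $(c+3z,c'-2z)$, so we can assume that no coordinate of $\alpha(c)$ or $\alpha(c')$ vanishes. A vector $(p,q)$ with $pq\neq0$ is the sum of
\[
(1,n+q),\qquad(-1,-n),\qquad(n+p,1),\qquad(-n,-1).
\]
For large $n$ these primitive vectors span four different lines, which avoid any given finite set of lines. Lift the four vectors for $\alpha(c)$ to elements of $\Gamma$ whose homology classes add up to $c$, and give them exponent $2$. Do the same for $c'$ with exponent $3$.
\end{proof}

\begin{lem}\label{lem:malnormal}
If $x\langle h_i\rangle x^{-1}\cap\langle h_j\rangle\neq1$, then $i=j$ and $x\in\langle h_j\rangle$.
\end{lem}

\begin{proof}
Suppose $xh_i^px^{-1}=h_j^q$ with $q\neq0$. Applying $\alpha$ gives $i=j$ and $p=q$, so $x$ centralises $h_j^q$. This element is not conjugate into $G$, so its centraliser in $G*\bF$ is infinite cyclic. The centraliser contains $h_j$, which is not a proper power because $\alpha(h_j)$ is primitive.
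\end{proof}

A subgroup $H\leq\Gamma$ has \emph{type $j$} if for some $x\in\Gamma$
\[
H\subset x\langle h_j\rangle x^{-1}\qquad\text{and}\qquad H\not\subset x\langle h_j^{k_j}\rangle x^{-1}.
\]
Its \emph{weight} is then $\mu(H)=xh_j^{k_j}x^{-1}$. If $H$ has no type, put $\mu(H)=1$. Lemma~\ref{lem:malnormal} shows that type and weight are well defined. Clearly $\mu(H)$ commutes with $H$, and $\mu(xHx^{-1})=x\mu(H)x^{-1}$.

\begin{lem}\label{lem:rule}
For $H\leq\Gamma$ and $\gamma\in\Gamma$, one has $\gamma=\mu(\langle H,\gamma\rangle)$ if and only if $\gamma=\mu(H)$. In that case $H$ and $\langle H,\gamma\rangle$ have the same type, or both have none.
\end{lem}

\begin{proof}
This is obvious if $\gamma=1$. Otherwise either equation provides $x$ and $j$ with $\gamma=xh_j^{k_j}x^{-1}$ and $H\subset x\langle h_j\rangle x^{-1}$. It remains to note that $H$ lies in $\langle\gamma\rangle$ exactly when $\langle H,\gamma\rangle$ does.
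\end{proof}

\begin{lem}\label{lem:rigid}
Let $f\colon\Gamma\to\Gamma$ be a homomorphism with $f(h_j)^{k_j}=\mu(\langle f(h_j)\rangle)$ for every $j$. If every type occurs among the subgroups $\langle f(h_j)\rangle$, then $f$ is an inner automorphism.
\end{lem}

\begin{proof}
There are $r$ subgroups and $r$ types, so each $\langle f(h_j)\rangle$ has some type $i$. Writing $f(h_j)=xh_i^lx^{-1}$, the hypothesis gives $lk_j=k_i$. The exponents are prime, so $l=1$ and $k_i=k_j$. A principal element shares its exponent with no other, so $f$ takes each principal element to a conjugate of itself.

View $\Gamma$ as the fundamental group of a graph of groups with one vertex, labelled $G$, and two loops $a,b$ with trivial edge groups. Let $o$ be the vertex of the Bass--Serre tree with stabiliser $G$. The translation length $\ell$ counts the letters $a^{\pm1},b^{\pm1}$ in a cyclically reduced word. If the axes of $f(a)$ and $f(b)$ were at distance $d>0$, we would have $\ell(f(ab))=2+2d$, whereas $\ell(ab)=2$. After conjugating $f$, both axes therefore pass through $o$.

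Since $\langle a\rangle$ is transitive on the vertices of its axis, any conjugate of $a$ whose axis contains $o$ is a conjugate by an element of $G$. The same holds for $b$. Conjugating again, we have $f(a)=a$ and $f(b)=xbx^{-1}$ with $x\in G$. The word $axbx^{-1}$ is conjugate into $\bF$ only if $x=1$. Hence $f$ is the identity on $\bF$.

Let $g$ be one of the generators of $G$, and suppose that $f(g)\notin G$. Choose the signs in the principal element $gw=g\,a^{\pm1}b^{\pm n}$ so that neither end of $w$ cancels cyclically against the reduced word for $f(g)$. Then $\ell(f(g)w)>\ell(w)=\ell(gw)$, a contradiction. So $f(g)\in G$. As $f(g)w$ is conjugate to $gw$, the conjugacy theorem for free products \cite[Theorem~IV.1.4]{Lyndon-Schupp} gives $f(g)=g$.
\end{proof}

\section{Holomorphic tori and their colourings}\label{sec:colourings}

In this section and the next, $(X,\omega)$ is a closed connected symplectic four-manifold with $[\omega]$ integral. We fix a finite set $\cA\subset H_2(X;\bZ)$, and the class $E$ of an embedded symplectic sphere of square $-1$, satisfying
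\begin{equation}\label{eqn:classes}
\omega(A)=\omega(E)=1,\qquad c_1(A)=A\cdot A'=A\cdot E=0\qquad\text{for all }A,A'\in\cA.
\end{equation}
Let $\cJ$ be the space of smooth $\omega$-tame almost complex structures. A \emph{curve} is the image of a simple holomorphic map from a closed connected Riemann surface. For compactness, transversality and intersection theory we refer to \cite{MS:curves,Wendl}.

We will use S\'evennec's convexity, cf.\ \cite[Proposition~2.1]{MNW}. Fix a complex structure $J_*$ on a vector space, and write others as $(1+S)J_*(1+S)^{-1}$ with $S$ anti-linear. If a two-form tames $J_*$, then the structures which it tames form a convex set in the coordinate $S$. Interpolation in this coordinate respects any subspace preserved by $J_*$ and by both endpoints.

Since $1$ is the least positive area, a stable map in one of the classes \eqref{eqn:classes} has just one non-constant component, and that component is simple. This has the following consequences for every $J\in\cJ$.
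\begin{itemize}
\item The class $E$ is represented by a unique curve $E_J$. It is an embedded sphere which depends smoothly on $J$, by automatic transversality and compactness \cite{HLS,McDuff}.
\item By adjunction, a curve whose class lies in $\cA$ is an embedded torus or a sphere with one singular point. We call these \emph{$\cA$-tori} and \emph{$\cA$-spheres}.
\item By positivity of intersections, all these curves are pairwise disjoint.
\end{itemize}
Let $\cN\subset\cJ$ be the closed set of structures which admit an $\cA$-sphere. These spheres have index $-2$, so generic paths avoid $\cN$.

The $\cA$-tori have index zero. Call $J\notin\cN$ \emph{regular} if all their normal Cauchy--Riemann operators are invertible. There are then finitely many $\cA$-tori, each with a sign defined by spectral flow \cite{Taubes}. Let $Z_J$ be their union. The \emph{oriented meridian} of an $\cA$-torus is the boundary of a complex normal disc if the sign is positive, and the reverse loop otherwise.

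A \emph{colouring} of a regular $J$ is a homomorphism
\[
f\colon\ \pi_1(X\setminus Z_J,\,E_J)\to\Gamma,
\]
with the simply connected set $E_J$ serving as base point, such that for every $\cA$-torus $T$
\begin{equation}\label{eqn:colouring}
f(\text{oriented meridian of }T)=\mu\bigl(f(\pi_1(\partial\nu T))\bigr).
\end{equation}
Here $\nu T$ is a tubular neighbourhood. The condition does not depend on the path joining $\partial\nu T$ to $E_J$. Write $\Col(J)$ for the set of colourings, on which $\Gamma$ acts by conjugation. Let $n_j(f)$ be the signed number of tori for which $f(\pi_1(\partial\nu T))$ has type $j$.

\begin{thm}\label{thm:transport}
For regular $J$ and $J'$ there is a canonical bijection $\Col(J)\to\Col(J')$. These bijections are $\Gamma$-equivariant, preserve each $n_j$, and are compatible with composition. They are natural under symplectomorphisms which preserve $\cA$ and $E$.
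\end{thm}

The bijection will be transport along a path. In this section we define it and study homotopies which avoid $\cN$.

Let $P$ be a compact interval or disc, and let $\{J_p\}_{p\in P}$ be a smooth family in $\cJ\setminus\cN$. Suppose that
\[
M=\{(p,T)\mid T\text{ is an $\cA$-torus for }J_p\}
\]
is cut out transversely, both over $P$ and over $\partial P$. Then $M$ is a compact manifold of the same dimension as $P$. The determinant line orients it relative to the projection $\pi\colon M\to P$. The regular values of $\pi$ are the points where $J_p$ is regular, and the local degree at a torus is its sign. Writing $T_m$ for the torus given by $m\in M$, put
\[
\cC=\bigcup_{m\in M}\{\pi(m)\}\times T_m,\qquad \cE=\bigcup_{p\in P}\{p\}\times E_{J_p}.
\]

\begin{lem}\label{lem:embedded}
The set $\cC$ is an embedded co-oriented submanifold of $P\times X$ of codimension two, disjoint from $\cE$. Over a regular value, the co-orientation gives the oriented meridians.
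\end{lem}

\begin{proof}
The universal torus over $M$ maps injectively to $P\times X$, because distinct tori for the same $J_p$ are disjoint. A non-zero vector in $\ker d\pi_m$ is a non-zero solution of the normal Cauchy--Riemann equation on $T_m$. Its zeros count positively and the normal bundle has degree zero, so it vanishes nowhere. Hence the map is an immersion. The co-orientation comes from the relative orientation of $\pi$ and the complex orientations of $T_m$ and $X$.
\end{proof}

Call the family \emph{generic} if, in addition, $\pi$ has finite fibres.

\begin{lem}\label{lem:generic}
A family in $\cJ\setminus\cN$ which is generic over $\partial P$ can be made generic by an arbitrarily small perturbation relative to $\partial P$.
\end{lem}

\begin{proof}
First achieve transversality. The map $\pi$ is proper between the interiors of $M$ and $P$. Approximate it there, in the strong $C^\infty$ topology, by a Morse function if $\dim P=1$, and by a map with only folds and cusps if $\dim P=2$ \cite{Whitney}. The result $\pi'$ has finite fibres, and agrees with $\pi$ to infinite order along $\partial M$.

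The set $\bigcup_m\{\pi'(m)\}\times T_m$ is an embedded submanifold close to $\cC$. Along it define $J'_{\pi'(m)}(x)=J_{\pi(m)}(x)$, and extend this to a small perturbation of the family relative to $\partial P$. By compactness and the implicit function theorem, the new moduli space is a small deformation of $M$. It contains every pair $(\pi'(m),T_m)$, so it consists of exactly these pairs.
\end{proof}

Fix a generic family. A \emph{colouring over} an open set $Q\subset P$ is an isomorphism class of principal $\Gamma$-bundles on $(Q\times X)\setminus\cC$, equipped with a section over $\cE|_Q$. We require the holonomy to satisfy \eqref{eqn:colouring} on the normal circle bundle of $\cC$ along each $T_m$. These objects have no automorphisms, since the complement of $\cC$ in each fibre is connected and meets $\cE$. So colourings form a sheaf on $P$.

\begin{prop}\label{prop:locally constant}
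This sheaf is locally constant, with stalk $\Col(J_q)$ at a regular value $q$. For a section over a connected open set, the numbers $n_j$ are the same at all regular values.
\end{prop}

\begin{proof}
Fix $p\in P$ and $m\in\pi^{-1}(p)$. We first straighten $\cC$ near $T_m$. The non-zero normal fields in $\ker d\pi_m$ vanish nowhere, so the normal bundle has an oriented trivialisation in which they are all constant. Use it to identify a tubular neighbourhood with $T_m\times D^2$. For $m'$ near $m$, the torus $T_{m'}$ is the graph of a function $z\mapsto e(z,m')$, where $e(z,m)=0$. Fix $z_0\in T_m$ and put
\[
e_\tau(z,m')=(1-\tau)\,e(z,m')+\tau\,e(z_0,m'),\qquad 0\leq\tau\leq1.
\]
On $\ker d\pi_m$ the derivative of $e_\tau(z,\cdot)$ is injective and independent of $(\tau,z)$. Hence the maps $m'\mapsto(\pi(m'),e_\tau(z,m'))$ are embeddings on one neighbourhood of $m$, for all $(\tau,z)$.

Now let $\pi^{-1}(p)=\{m_1,\dots,m_l\}$, and choose such tubes $\nu_i\cong T^2\times D^2$, disjoint from one another and from a tubular neighbourhood of $E_{J_p}$. Let $P'$ be a sufficiently small contractible neighbourhood of $p$. Over $P'$, the graphs of the $e_\tau$ give an isotopy of $\cC$ through closed submanifolds which stay in the interiors of the tubes. Its velocity is tangent to the $D^2$ factors, so it extends to an ambient isotopy over $P'$ supported in the tubes. We may therefore assume that
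\[
\cC\cap(P'\times\nu_i)=T^2\times M_i,
\]
where $M_i\subset P'\times\operatorname{int}D^2$ is a properly embedded co-oriented submanifold of codimension two.

Let $Q$ be either $P'$ or a regular value in $P'$, and put $W_i=(Q\times D^2)\setminus M_i$. As $Q\times D^2$ is contractible, $\pi_1(W_i)$ is generated by the conjugates of oriented meridians. Linking number gives a homomorphism $\lk\colon\pi_1(W_i)\to\bZ$ which sends each of them to $1$. Consider a homomorphism
\[
f\colon\ \pi_1(T^2\times W_i)=\bZ^2\times\pi_1(W_i)\to\Gamma,
\]
and put $H_i=f(\bZ^2)$. Condition \eqref{eqn:colouring} says that the image $\gamma$ of every conjugate of an oriented meridian satisfies $\gamma=\mu(\langle H_i,\gamma\rangle)$. By Lemma~\ref{lem:rule} this means $\gamma=\mu(H_i)$. So the condition holds exactly when $f=\mu(H_i)^{\lk}$ on $\pi_1(W_i)$. Conversely, this formula extends any homomorphism on $\bZ^2$, because $\mu(H_i)$ commutes with $H_i$.

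By van Kampen's theorem, colourings over $Q$ therefore correspond to homomorphisms
\[
\pi_1\Bigl(X\setminus\bigcup_i\operatorname{int}\nu_i,\ E_{J_p}\Bigr)\to\Gamma
\]
which send the $i$-th circle $\partial D^2$ to $\mu(H_i)^{d_i}$, where $d_i=\lk(\partial D^2)$. This description does not depend on $Q$. So restriction from $P'$ to any regular value in $P'$ is bijective. Regular values are dense, and every point has arbitrarily small neighbourhoods of this kind, which proves the first assertion. Finally, by Lemma~\ref{lem:rule}, at each regular value in $P'$ the number $n_j$ is the sum of those $d_i$ for which $H_i$ has type $j$.
\end{proof}

A locally constant sheaf on an interval or a disc is constant. Together with Lemma~\ref{lem:generic}, this gives the following.

\begin{cor}\label{cor:homotopy}
A generic path between regular structures $J$ and $J'$ defines a $\Gamma$-equivariant bijection $\Col(J)\to\Col(J')$ which preserves the $n_j$. This transport is compatible with concatenation, and depends only on the homotopy class of the path in $\cJ\setminus\cN$ relative to its ends.
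\end{cor}

\section{Nodal spheres}\label{sec:nodal}

It remains to show that transport around $\cN$ is trivial. Let $\cN_1\subset\cN$ consist of the structures which have exactly one $\cA$-sphere, that sphere being immersed. By adjunction it then has a single transverse double point.

Pairs of $\cA$-spheres, and $\cA$-spheres with a critical point, have expected dimension $-4$; see \cite[Section~2.1]{Wendl} for the latter. An immersed $\cA$-sphere has normal bundle of degree $-2$, so its normal operator is injective with two-dimensional cokernel. Thus, near a point of $\cN_1$, the set $\cN$ coincides with $\cN_1$ and is a submanifold of codimension two. A disc in general position meets $\cN$ only in $\cN_1$, and transversely. Since $\cJ$ is contractible, $\pi_1(\cJ\setminus\cN)$ is normally generated by small meridians of $\cN_1$. Meridians at points of one path component of $\cN_1$ are conjugate up to inversion. We may therefore compute at one convenient point of each component.

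The next lemma is a local version of the device by which Lee and Parker \cite{Lee-Parker} confine holomorphic curves using a holomorphic two-form.

\begin{lem}\label{lem:model}
Every path component of $\cN_1$ contains a structure $J$ with the following properties. It has finitely many $\cA$-tori, and arbitrarily close to it there are regular structures $J'$ with the same $\cA$-tori as $J$ and with $E_{J'}=E_J$.
\end{lem}

\begin{proof}
Start with any point of the component, and let $C$ be its $\cA$-sphere. The tame structures which make $C$ holomorphic form a convex set. Generic paths in this set have no other $\cA$-sphere, so they lie in $\cN_1$. We are thus free to change the structure, provided $C$ stays holomorphic and the final structure lies in $\cN_1$.

Choose smooth coordinates $(z_1,z_2)$ at the node in which $C=\{z_1z_2=0\}$ and the almost complex structure is standard at the origin. Deform it to be standard near the origin. Since $C\simeq S^1\vee S^2$ and $c_1(C)=0$, there is a nowhere vanishing $(2,0)$-form $\Omega$ near $C$ which equals $dz_1\wedge dz_2$ near the node.

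We claim that there is a closed form $\eta$ near $C$ which equals $\operatorname{Re}\Omega$ at the points of $C$. Identify a neighbourhood of $C$ with the self-plumbing of a disc bundle over $S^2$, whose fibres near the node are coordinate discs. Let $K$ be the radial homotopy operator of the disc bundle. Since $\operatorname{Re}\Omega$ pulls back to zero on $S^2$,
\[
\eta:=dK(\operatorname{Re}\Omega)=\operatorname{Re}\Omega-K(d\operatorname{Re}\Omega).
\]
The last term vanishes at the points of the zero section, and on the whole plumbing region. So $\eta$ descends to the neighbourhood and has the required values.

Recall that an almost complex structure on an oriented four-manifold is determined by its oriented plane of anti-invariant two-forms. Any oriented plane on which the wedge product is positive definite arises in this way. For a small function $\lambda$, let $J_\lambda$ be the structure near $C$ defined by the plane
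\[
\langle\,\eta-\lambda\omega,\ \operatorname{Im}\Omega\,\rangle.
\]
An anti-invariant form vanishes on complex lines, so
\begin{equation}\label{eqn:eta}
\eta(v,J_\lambda v)=\lambda\,\omega(v,J_\lambda v).
\end{equation}
Take $\lambda\geq0$ vanishing exactly on $C$. Then $J_\lambda$ agrees with the previous structure along $C$, so it is tame on a closed regular neighbourhood $U$ of $C$. The form $\eta$ is exact on $U$, since $H_2(U)=\bZ[C]$ and $\int_C\eta=0$. By \eqref{eqn:eta}, the only $J_\lambda$-curve in $U$ is $C$.

Extend $J_\lambda|_U$ generically to $J\in\cJ$. Every curve other than $C$ leaves $U$. Hence $J\in\cN_1$, and all the $\cA$-tori have invertible normal operator. They cannot accumulate at a torus, and they cannot accumulate at $C$, so there are finitely many.

Let $\chi\geq0$ be positive on $C$, with support in $\operatorname{int}U$ and disjoint from these tori and from $E_J$. Define $J'$ by replacing $\lambda$ with $\lambda+\epsilon\chi$, for small $\epsilon>0$. By \eqref{eqn:eta} there is now no curve at all in $U$. By compactness, every $J'$-curve with class in $\cA$ lies near one of the old tori. There $J'=J$, so the curve is that torus.
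\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
Take $J$ as in Lemma~\ref{lem:model}, with $\cA$-sphere $C$, and let $Z$ be the union of its $\cA$-tori. Let $O$ be an open regular neighbourhood of $Z\cup C$, disjoint from a tubular neighbourhood $\nu$ of $E_J$. For all structures close enough to $J$, every $\cA$-torus lies in $O$ and the exceptional sphere lies in $\nu$.

Represent a small meridian at $J$ by a generic loop of such structures, based at a structure $J'$ provided by the lemma. Regard it as a path over $[0,1]$. A colouring over this path restricts to a $\Gamma$-bundle on $[0,1]\times(X\setminus O)$, trivialised on $[0,1]\times\nu$. So the colourings at its two ends agree on $\pi_1(X\setminus O,E_J)$. Now $Z_{J'}=Z$, and
\[
\pi_1(X\setminus O)\cong\pi_1(X\setminus(Z\cup C))\to\pi_1(X\setminus Z)
\]
is surjective because $C$ has codimension two. The two colourings are therefore equal.

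It follows that transport around every loop in $\cJ\setminus\cN$ is trivial. The bijections of Corollary~\ref{cor:homotopy} are then independent of the path. Naturality is clear from their construction.
\end{proof}

\begin{cor}\label{cor:action}
Suppose that every symplectomorphism of $X$ preserves $\cA$ and $E$, and let $J$ be regular. Then $\pi_0\Symp(X,\omega)$ acts on $\Col(J)$. The action commutes with $\Gamma$ and preserves the $n_j$.
\end{cor}

\begin{proof}
Let $\phi$ act by transport $\Col(J)\to\Col(\phi^*J)$ followed by $\phi_*$. This is an action by naturality. If $\phi_\tau$ is a symplectic isotopy starting at the identity, then $\phi_\tau^*J$ is a generic path, and transport along it is pull-back by $\phi_\tau$. So the identity component acts trivially.
\end{proof}

\section{The trefoil block}\label{sec:block}

To use Corollary~\ref{cor:action} we need one almost complex structure whose $\cA$-tori are all known. We obtain it from an explicit form of Fintushel--Stern surgery \cite{Fintushel-Stern} along the trefoil knot. As in the work of Ionel and Parker \cite{Ionel-Parker}, holomorphic tori will correspond to fixed points of a surface diffeomorphism.

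Give $T^*T^2$ coordinates $x\in\bR^2/\bZ^2$ and $y\in\bR^2$, and put $\omega_{\can}=dx_1\wedge dy_1+dx_2\wedge dy_2$.

\begin{prop}\label{prop:block}
There is a symplectic four-manifold $(V,\omega_V)$, with a compatible almost complex structure $J_V$, a compact domain $V_0$ and a torus $D\subset\operatorname{int}V_0$, having the following properties.
\begin{enumerate}
\item The complement of $V_0$ is identified with $\{|y|>5\}\subset T^*T^2$, so that
\[
\omega_V=\omega_{\can}+dx_1\wedge dx_2.
\]
On this end $J_V$ has constant coefficients and is tamed by $\omega_{\can}$.
\item The identification extends to a smooth map $q\colon V\to T^*T^2$, taking $V_0$ to $\{|y|\leq5\}$, such that $\omega_V-q^*(\omega_{\can}+dx_1\wedge dx_2)$ is zero in $H^2_c(V;\bR)$.
\item The torus $D$ is holomorphic, of square zero and area one, and its normal operator is invertible. There is no other curve of area one in $V$.
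\item The map $\pi_1(\partial V_0)\to\pi_1(V_0\setminus D)$ becomes an isomorphism once the $x_2$-circle is killed on both sides. The circle in the $y$-plane then becomes a meridian of $D$, and $\pi_1(\partial\nu D)$ surjects onto the quotient.
\end{enumerate}
\end{prop}

We begin with the surface diffeomorphism. Choose a smooth function $\varphi$ on $[0,\infty)$ which equals $\pi\varrho^2/6$ near $[0,1]$ and is constant on $[3,\infty)$, with
\[
\varphi'>0\ \text{ on }(0,3),\qquad\varphi''<0\ \text{ on }[2,3),\qquad|\varphi''(\varrho)|\leq3,\qquad\varphi'(\varrho)\leq3\varrho.
\]
Let $\chi$ vanish near $[0,1]$ and equal $1$ on $[2,\infty)$. For small $\epsilon>0$ and $u\in\bR^2$ put
\[
F(u)=\varphi(|u|)+\epsilon\,\chi(|u|)\,u_1,
\]
and let $\psi_t$ be the flow of $(-\partial_2F,\partial_1F)$. Then $\psi_1$ is rotation by $\pi/3$ near the unit disc, and translation by $(0,\epsilon)$ near infinity.

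Let $S_0$ be a flat hexagonal torus with a round open disc about the origin removed, scaled so that $S_0$ has area $\pi$. The rotations of order six act on $S_0$ without fixed points. Glue $S_0$ to $\{|u|\geq1\}$ using action-angle coordinates. This gives an open surface $S$ with an area form $\sigma$. One of the two rotations fits together with $\psi_1$ to give an area-preserving diffeomorphism $\theta$ of $S$.

\begin{lem}\label{lem:fixed point}
For small $\epsilon$ the map $\theta$ has exactly one fixed point $u_*$, and it is hyperbolic.
\end{lem}

\begin{proof}
The Hessian of $F$ has norm less than $2\pi$. By Yorke's estimate \cite{Yorke}, non-constant periodic orbits have period greater than $1$. So the fixed points are the critical points of $F$ in $\{|u|\geq1\}$. There are none with $|u|\leq2$ when $\epsilon$ is small. For $|u|\geq2$ they are the points $(-\varrho,0)$ with $\varphi'(\varrho)=\epsilon$, and there is just one. The Hessian there has eigenvalues $\varphi''(\varrho)<0$ and $\epsilon/\varrho>0$.
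\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let
\[
V=(\bR/\bZ)_s\times\frac{\bR_t\times S}{(t+1,z)\sim(t,\theta(z))},\qquad\omega_V=ds\wedge dt+\sigma.
\]
On the part where $|u|\geq1$ the function $w=\psi_t(u)$ is well defined, and $(s,t,w)$ identifies that part with $T^2\times\{|w|\geq1\}$. Put $V_0=V\setminus\{|w|>5\}$ and $D=\{w=u_*\}$. Let $J_V$ send $\partial_s$ to $\partial_t$. On $TS$ let it be any $\sigma$-compatible structure which is independent of $s$, and standard in the coordinate $u$ where $|w|\geq4$ and $0\leq t\leq1$.

(1) On the end we have $w=(u_1,u_2+\epsilon t)$. Define
\[
x_1=s+(1-\epsilon)w_1,\qquad x_2=t-w_2,\qquad y_1=w_2,\qquad y_2=w_1.
\]
Substitution gives $\omega_V=\omega_{\can}+dx_1\wedge dx_2$, and
\begin{align*}
\omega_{\can}={}&(ds\wedge du_2+dt\wedge du_1)\\
&+\epsilon\,ds\wedge dt+(2-\epsilon)\,du_1\wedge du_2+\epsilon(2-\epsilon)\,du_1\wedge dt.
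\end{align*}
The bracket is anti-invariant. If a vector $v$ has components $v'$ and $v''$ in the $(s,t)$ and $u$ directions, then
\[
\omega_{\can}(v,J_Vv)\geq\epsilon|v'|^2+(2-\epsilon)|v''|^2-\epsilon(2-\epsilon)|v'||v''|,
\]
which is positive definite.

(2) Define $q$ by keeping $(s,t)$ and cutting off $w$ inside $V_0$. Since $\theta_*-1$ is invertible on $H_1(S;\bZ)$, the manifold $V$ has the homology of $T^2$. Hence $H^2_c(V;\bR)\cong\bR$ is detected by integration over the fibre $\{s=t=0\}$. The integral in question is $\operatorname{area}(S_0)-\pi=0$.

(3) Both $ds\wedge dt$ and $\sigma$ are non-negative on complex lines, and the first has integer periods. It cannot integrate to zero over a curve, since the fibres $S$ contain no closed curves. So a curve of area one has degree one over $T^2$, and $\sigma$ vanishes on it. It is therefore tangent to $\langle\partial_s,\partial_t\rangle$ and comes from a fixed point of $\theta$. By Lemma~\ref{lem:fixed point} it is $D$. The normal operator of $D$ has the form $\partial_s+\mathbf{A}$, where $\mathbf{A}$ is the self-adjoint asymptotic operator of the fixed point. The fixed point is non-degenerate, so $\mathbf{A}$ has no kernel. Fourier expansion in $s$ shows that $\partial_s+\mathbf{A}$ is invertible.

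(4) Let $K$ be the mapping torus of $\theta|_{S_0}$. It is Seifert fibred over a disc, with exceptional fibres of multiplicities $2$ and $3$. In the boundary coordinates $(t,\arg w)$ a regular fibre has slope $(6,1)$, so it meets the $t$-circle once. Filling $K$ along the $t$-circle therefore gives a Seifert manifold over $S^2$ with two exceptional fibres, which has cyclic fundamental group. That group is trivial, since the $t$-circle generates $H_1(K)$. So the $t$-circle normally generates $\pi_1(K)$; in fact $K$ is a trefoil exterior.

Now $V_0\setminus D$ is the union of $S^1\times K$ and $T^2\times(\{1\leq|w|\leq5\}\setminus\{u_*\})$. Killing the $t$-circle kills $\pi_1(K)$, and with it the circle $|w|=1$. What remains is $\bZ^2$, generated by the $s$-circle and by the circle $|w|=5$, and the latter has become a meridian of $D$. The $s$- and $t$-circles are the $x_1$- and $x_2$-circles, which proves (4).
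\end{proof}

\section{A family of blow-ups}\label{sec:family}

We first realise the data of Section~\ref{sec:weights} by Lagrangian tori, adapting Gompf's construction \cite{Gompf} of symplectic manifolds with prescribed fundamental group.

\begin{lem}\label{lem:Y}
Fix a sign $\varepsilon=\pm1$. There is a closed symplectic four-manifold $(Y,\omega_Y)$ with $[\omega_Y]$ integral, containing Lagrangian tori $L_1,\dots,L_r$ with disjoint Weinstein neighbourhoods $\{|y|\leq\delta\}$, such that the following hold.
\begin{enumerate}
\item The complement $Y^\circ$ of the open neighbourhoods has fundamental group $\Gamma$. On its $j$-th boundary component the $x_1$-circle, the $x_2$-circle and the anticlockwise $y$-circle represent $h_j$, $1$ and $h_j^{\varepsilon k_j}$.
\item There is a closed two-form $\kappa$ on $Y$, with integral class, which equals $dx_1\wedge dx_2$ on every neighbourhood.
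\end{enumerate}
\end{lem}

\begin{proof}
Take a finite presentation of $\Gamma$ with relators $R_i$, and words $W_j$ representing the $h_j$. Add a generator $z$. Replace the relators by $z$ and the $zR_i$, and the words by $zW_j$. All of these are now primitive in the free group on the generators. View that group as the fundamental group of a handlebody with boundary $\Sigma$. Its automorphisms are induced by diffeomorphisms of the handlebody \cite{McMillan}, so primitive elements are represented by non-separating simple closed curves on $\Sigma$. Including the meridians of the handlebody, we obtain such curves $c_1,\dots,c_{p+r}$ with
\[
\Gamma=\pi_1(\Sigma)/\langle\!\langle c_1,\dots,c_p\rangle\!\rangle,
\]
where $c_{p+j}$ represents the conjugacy class of $h_j$. The curves may intersect one another. Fix a point $*\in\Sigma$ away from them.

Let $\Sigma'$ be a surface of genus $p+r$, with a standard system of curves $d_i,d_i'$. The tori $\Lambda_i=c_i\times d_i$ in $\Sigma\times\Sigma'$ are disjoint and Lagrangian for a product form, and they miss $\{*\}\times\Sigma'$. Choose closed one-forms $\xi_i$ on $\Sigma$ and $\zeta_i$ on $\Sigma'$, which restrict to volume forms on $c_i$ and $d_i$, with $\zeta_i$ vanishing on the other $d_l$. Add a small multiple of $\sum_{i\leq p}\xi_i\wedge\zeta_i$ to the symplectic form. Then $\Lambda_1,\dots,\Lambda_p$ become symplectic, and the other tori stay Lagrangian.

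Along each of $\Lambda_1,\dots,\Lambda_p$ and $\{*\}\times\Sigma'$, form the symplectic sum \cite{Gompf} with a manifold containing a square-zero surface of the same genus and area, whose complement is simply connected. In genus $g$ one can take a smooth curve of bidegree $(2,g+1)$ in $\bP^1\times\bP^1$, blown up at $4g+4$ of its points. The resulting manifold $Y'$ has fundamental group $\Gamma$.

Fix $i>p$. Let $c_i'$ be a loop in $\Sigma\setminus\{*\}$, based near $*$, which crosses $c_i$ once. The singular torus $c_i'\times d_i'$ meets $\Lambda_i$ once, and misses all the other surfaces above. It exhibits the meridian of $\Lambda_i$ as a commutator, one of whose entries is a copy of $d_i'$ lying next to $\{*\}\times\Sigma'$. That loop has been killed by the sum. So removing $\Lambda_{p+1},\dots,\Lambda_{p+r}$ from $Y'$ does not change the fundamental group.

Choose Weinstein coordinates at $\Lambda_{p+j}$ in which the $x_1$- and $x_2$-circles are $c_{p+j}$ and $d_{p+j}$. Perform Luttinger surgery \cite{ADK,Luttinger}, so as to add $\varepsilon k_j$ times the $x_1$-circle to the meridian. The regluing preserves the two coordinate circles. This gives a symplectic manifold $Y$, whose Lagrangian core tori $L_j$ satisfy (1).

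The symplectic form is exact on the Weinstein neighbourhoods, so its class comes from the compactly supported cohomology of their complement. A small perturbation supported in that complement makes the class rational, and rescaling makes it integral.

Finally, consider the exact sequence
\[
H^2(Y;\bZ)\to\bigoplus_jH^2(L_j;\bZ)\to H^3(Y^\circ,\partial Y^\circ;\bZ)\cong H_1(\Gamma;\bZ).
\]
The second map takes the class $[dx_1\wedge dx_2]$ on $L_j$ to the $j$-th $y$-circle, up to a sign independent of $j$. By Lemma~\ref{lem:list}(3) the sum of these classes extends to $Y$, which gives (2).
\end{proof}

For a large integer $N$ the form $\omega_N=N\omega_Y+\kappa$ is symplectic and integral. In the coordinates $(x,Ny)$ near $L_j$ it equals $\omega_{\can}+dx_1\wedge dx_2$. By Proposition~\ref{prop:block}(1) we can remove $\{N|y|\leq5\}$ and insert a copy $V_{0,j}$ of $V_0$. Doing this for every $j$ gives a closed symplectic manifold $(X_0,\omega_0)$, containing $Y^\circ$ and copies $D_1,\dots,D_r$ of the torus $D$. Write $Z=\bigcup_jD_j$.

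\begin{lem}\label{lem:X0}
The class $[\omega_0]$ is integral, and $X_0$ is simply connected. The inclusion of $Y^\circ$ identifies $\pi_1(X_0\setminus Z)$ with $\Gamma$. The image of $\pi_1(\partial\nu D_j)$ is $\langle h_j\rangle$, and for one choice of $\varepsilon$ the oriented meridian of every $D_j$ is $h_j^{k_j}$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:block}(2), the class $[\omega_0]$ is the pull-back of $[\omega_N]$ under a map $X_0\to Y$. The $x_2$-circles are trivial in $\pi_1(Y^\circ)$. So Proposition~\ref{prop:block}(4) and van Kampen's theorem give $\pi_1(X_0\setminus Z)=\Gamma$, and the stated images of $\pi_1(\partial\nu D_j)$. All the blocks are identical, so the oriented meridian of $D_j$ is the $j$-th $y$-circle up to an inversion which is independent of $j$. This determines $\varepsilon$. The meridians normally generate $\Gamma$ by Lemma~\ref{lem:list}(2), so $\pi_1(X_0)=1$.
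\end{proof}

The purpose of the parameter $N$ is to enlarge $Y^\circ$ while the tori $D_j$ keep area one. By the \emph{capacity} of a ball of radius $R$ we mean $\pi R^2$.

\begin{lem}\label{lem:J}
For large $N$ there are smooth families, indexed by $z\in Y^\circ$, of Darboux balls $B_z\subset X_0\setminus Z$ of capacity $3$ centred at $z$, and of $\omega_0$-tame almost complex structures $I_z$. The structure $I_z$ is standard on $B_z$ and equals $J_V$ on the blocks. Its only curves of area one are $D_1,\dots,D_r$.
\end{lem}

\begin{proof}
We fix two constants before choosing $N$. On the end of $V$ everything has constant coefficients. So there is $0<c<1$ such that $J_V$ is tamed there by $c\,\omega_{\can}+dx_1\wedge dx_2$. By monotonicity in this flat end, there is also $R>5$ such that any curve which crosses the region $\{5\leq|y|\leq R\}$ has area greater than one. Let $V_R\subset V$ be the union of $V_0$ with this region. When $N\delta>2R$, the manifold $X_0$ contains copies $V_{R,j}$ of it.

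Fix an $\omega_Y$-compatible structure $J_Y$ on $Y$. The forms $\omega_Y+\kappa/N$ converge smoothly to $\omega_Y$. By Darboux's theorem with parameters they have charts centred at all $z\in Y^\circ$, defined on a ball of fixed radius in the Hermitian space $T_zY$, which converge as $N\to\infty$. We may assume that the charts avoid the regions $\{|y|\leq\delta/2\}$. After rescaling by $N$, each contains a ball $B_z$ of capacity $3$. For large $N$, both $J_Y$ and the standard structures of these charts are tamed by each of
\begin{equation}\label{eqn:two forms}
\omega_Y\qquad\text{and}\qquad cN\omega_Y+\kappa.
\end{equation}
So is $J_V$ on $V_{R,j}\setminus V_{0,j}$, by Proposition~\ref{prop:block}(1) and the choice of $c$.

By convexity and a partition of unity we can choose $I_z$, smoothly in $z$, to be $J_V$ on each $V_{R,j}$, standard on $B_z$, and tamed by both forms \eqref{eqn:two forms} outside the $V_{0,j}$. It is then tamed by $\omega_0$.

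A curve which misses all the $V_{0,j}$ lies in $Y$. Its $\omega_Y$-area is a positive integer, so its $\omega_N$-area is at least $(1-c)N$, which exceeds $1$ for large $N$. A curve of area one must therefore meet some $V_{0,j}$. By the choice of $R$ it lies in $V_{R,j}$, and by Proposition~\ref{prop:block}(3) it is $D_j$.
\end{proof}

The complex blow-up of the ball of capacity $3$ at its centre has a $U(2)$-invariant K\"ahler form which is standard near the boundary and gives the exceptional curve area one \cite[Section~7.1]{MS:intro}. Insert it in place of $B_z$. We obtain a simply connected symplectic manifold $(X_z,\omega_z)$, with integral symplectic class, a tame structure $J_z$ and an exceptional sphere $E_z$.

These manifolds form a smooth bundle $\cX\to Y^\circ$. The classes $[\omega_z]$ are locally constant, so by Moser's theorem the bundle is symplectic. It is locally Hamiltonian because the fibres are simply connected. Fix a base point $z_0$ and write $(X,\omega,J)$ for the fibre there. The monodromy is a homomorphism
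\[
\rho\colon\ \Gamma=\pi_1(Y^\circ,z_0)\to\pi_0\Symp(X,\omega).
\]
Put $\cA=\{[D_1],\dots,[D_r]\}$ and $E=[E_{z_0}]$. These classes satisfy \eqref{eqn:classes}.

\begin{lem}\label{lem:curves}
The only $J_z$-curves of area one are $E_z$ and the $D_j$. In particular $J_z$ is regular.
\end{lem}

\begin{proof}
Let $C\neq E_z$ have area one, and put $m=C\cdot E_z\geq0$. Its image in $X_0$ is an $I_z$-curve of area $1+m$, with multiplicity $m$ at the centre of $B_z$. Lelong's inequality gives $1+m\geq3m$. So $m=0$, and Lemma~\ref{lem:J} applies. Regularity follows from Proposition~\ref{prop:block}(3).
\end{proof}

\begin{lem}\label{lem:preserved}
Every symplectomorphism $\phi$ of $X$ preserves $\cA$ and $E$.
\end{lem}

\begin{proof}
The class $\phi_*E$ is an exceptional class of area one, so it is represented by a $J$-curve. By Lemma~\ref{lem:curves} it equals $E$.

Let $A\in\cA$. The tori $D_j$ all have the same sign, so the signed count of $J$-tori in class $A$ is non-zero. Hence so is the count of $\phi_*J$-tori in class $\phi_*A$. A generic path of almost complex structures has no spheres in this class, and its moduli space of tori is a compact oriented cobordism. So $\phi_*A$ is represented by a $J$-curve. It has square zero, and Lemma~\ref{lem:curves} shows that it lies in $\cA$.
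\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:preserved} and Corollary~\ref{cor:action}, the group $\pi_0\Symp(X,\omega)$ acts on
\[
\mathcal{T}=\{f\in\Col(J)\mid n_j(f)\neq0\text{ for all }j\},
\]
commuting with $\Gamma$. Blowing up does not change fundamental groups. So by Lemmas~\ref{lem:X0} and~\ref{lem:curves}, a colouring of $J$ is an endomorphism $f$ of $\Gamma$ with $f(h_j)^{k_j}=\mu(\langle f(h_j)\rangle)$ for all $j$. The identity is such a colouring, and has $n_j=\pm1$. By Lemma~\ref{lem:rigid}, $\mathcal{T}$ is exactly the set of inner automorphisms. Since $\Gamma$ has trivial centre, it acts freely and transitively on $\mathcal{T}$.

Let $\widetilde{Q}$ be the universal cover of $X_0\setminus Z$, viewed as a principal $\Gamma$-bundle. Pull it back to $X_z\setminus Z$ by the blow-down map. A point of the fibre $\widetilde{Q}_z$ trivialises the pull-back over $E_z$, and so defines a colouring of $J_z$. For $z=z_0$ this identifies $\mathcal{T}$ with $\widetilde{Q}_{z_0}$. Path lifting identifies $\pi_1(X_0\setminus Z,z_0)$ with the group of $\Gamma$-equivariant permutations of that fibre. The action on $\mathcal{T}$ is thus a homomorphism
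\[
\Psi\colon\ \pi_0\Symp(X,\omega)\to\pi_1(X_0\setminus Z,z_0)=\Gamma.
\]

Let $z_\tau$, $0\leq\tau\leq1$, be a loop in $Y^\circ$ based at $z_0$. Choose a symplectic trivialisation $\Phi_\tau\colon X\to X_{z_\tau}$ with $\Phi_0$ the identity, so that the monodromy is $\phi=\Phi_1$. The path $\Phi_\tau^*J_{z_\tau}$ runs from $J$ to $\phi^*J$. It consists of regular structures by Lemma~\ref{lem:curves}, so it is generic. A lift $\tilde z_\tau$ to $\widetilde{Q}$ defines colourings of the $J_{z_\tau}$, and their pull-backs by $\Phi_\tau$ form a colouring over this path. Hence $\phi$ acts on $\mathcal{T}$ by sending $\tilde z_0$ to $\tilde z_1$. This says that $\Psi\circ\rho$ is the identity of $\Gamma$.

As a smooth bundle, $\cX$ is obtained by blowing up $Y^\circ\times X_0$ fibrewise along the diagonal. That operation needs only a complex structure on the normal bundle and a tubular neighbourhood. The complex structure we used is compatible with $\omega_0$, so both extend along the whole diagonal of $X_0\times X_0$. The smooth monodromy therefore factors through $\pi_1(X_0)=1$.

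Finally, take a finite two-complex with fundamental group $G$, and let $B$ be the boundary of a regular neighbourhood of it in $\bR^6$. Then $\pi_1(B)=G$. Through the two-complex there is a smooth map $B\to Y^\circ$ which induces the inclusion $G\to\Gamma$. Pull $\cX$ back to $B$. The monodromy of the resulting bundle is smoothly trivial, and is split by $\Psi$ followed by the projection $G*\bF\to G$.
\end{proof}

\begin{rmk}
The size of the blow-up is essential. For a sufficiently small exceptional curve, the bundle extends symplectically over all of $X_0$ and its monodromy is trivial. In our family the classes $[D_j]-E$ have area zero, which prevents the centre of the blow-up from crossing a holomorphic torus.
\end{rmk}

\section{Further questions}\label{sec:questions}

The group $G$ entered through the motion of a blown-up point, and the manifolds were built by symplectic surgery.

\begin{qn}
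Does Corollary~\ref{cor:universal} hold for a minimal symplectic four-manifold, or for a simply connected projective surface?
\end{qn}

Colourings depend on holomorphic curves having codimension two and being disjoint, so our method is confined to dimension four.

\begin{qn}
Can symplectic isotopy of symplectomorphisms be undecidable on a closed simply connected manifold of dimension at least six?
\end{qn}

\begin{thebibliography}{99}

\bibitem{ADK} D.~Auroux, S.~K.~Donaldson and L.~Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, \emph{Math. Ann.} \textbf{326} (2003), 185--203.

\bibitem{Fintushel-Stern} R.~Fintushel and R.~J.~Stern, Knots, links, and 4-manifolds, \emph{Invent. Math.} \textbf{134} (1998), 363--400.

\bibitem{Gompf} R.~E.~Gompf, A new construction of symplectic manifolds, \emph{Ann. of Math.} \textbf{142} (1995), 527--595.

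\bibitem{Higman} G.~Higman, Subgroups of finitely presented groups, \emph{Proc. Roy. Soc. London Ser. A} \textbf{262} (1961), 455--475.

\bibitem{HLS} H.~Hofer, V.~Lizan and J.-C.~Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds, \emph{J. Geom. Anal.} \textbf{7} (1997), 149--159.

\bibitem{Ionel-Parker} E.-N.~Ionel and T.~H.~Parker, Gromov invariants and symplectic maps, \emph{Math. Ann.} \textbf{314} (1999), 127--158.

\bibitem{KSW} A.~Keating, I.~Smith and M.~Wemyss, Splitting symplectic monodromy, \emph{SIGMA} \textbf{22} (2026), 080, arXiv:2601.20438.

\bibitem{Lee-Parker} J.~Lee and T.~H.~Parker, A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces, \emph{J. Differential Geom.} \textbf{77} (2007), 483--513.

\bibitem{LLW} J.~Li, T.-J.~Li and W.~Wu, Symplectic Torelli groups of rational surfaces, arXiv:2212.01873.

\bibitem{Luttinger} K.~M.~Luttinger, Lagrangian tori in $\mathbb{R}^4$, \emph{J. Differential Geom.} \textbf{42} (1995), 220--228.

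\bibitem{Lyndon-Schupp} R.~C.~Lyndon and P.~E.~Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{MNW} P.~Massot, K.~Niederkr\"uger and C.~Wendl, Weak and strong fillability of higher dimensional contact manifolds, \emph{Invent. Math.} \textbf{192} (2013), 287--373.

\bibitem{McDuff} D.~McDuff, The structure of rational and ruled symplectic 4-manifolds, \emph{J. Amer. Math. Soc.} \textbf{3} (1990), 679--712.

\bibitem{MS:curves} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

\bibitem{MS:intro} D.~McDuff and D.~Salamon, \emph{Introduction to symplectic topology}, 3rd ed., Oxford University Press, 2017.

\bibitem{McMillan} D.~R.~McMillan, Homeomorphisms on a solid torus, \emph{Proc. Amer. Math. Soc.} \textbf{14} (1963), 386--390.

\bibitem{Quinn} F.~Quinn, Isotopy of 4-manifolds, \emph{J. Differential Geom.} \textbf{24} (1986), 343--372.

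\bibitem{Seidel:lectures} P.~Seidel, Lectures on four-dimensional Dehn twists, in \emph{Symplectic 4-manifolds and algebraic surfaces}, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

\bibitem{Seidel:bias} P.~Seidel, A biased view of symplectic cohomology, in \emph{Current developments in mathematics 2006}, International Press, 2008, 211--253.

\bibitem{Sheridan-Smith} N.~Sheridan and I.~Smith, Symplectic topology of $K3$ surfaces via mirror symmetry, \emph{J. Amer. Math. Soc.} \textbf{33} (2020), 875--915.

\bibitem{Shevchishin-Smirnov} V.~Shevchishin and G.~Smirnov, Elliptic diffeomorphisms of symplectic 4-manifolds, \emph{J. Symplectic Geom.} \textbf{18} (2020), arXiv:1708.01518.

\bibitem{Smirnov:K3} G.~Smirnov, Symplectic mapping class groups of $K3$ surfaces and Seiberg--Witten invariants, \emph{Geom. Funct. Anal.} \textbf{32} (2022), 280--301.

\bibitem{Smirnov:tori} G.~Smirnov, Symplectic mapping class groups of blowups of tori, \emph{J. Topol.} \textbf{16} (2023), arXiv:2208.07916.

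\bibitem{Smith} I.~Smith, Stability conditions in symplectic topology, in \emph{Proceedings of the International Congress of Mathematicians, Rio de Janeiro 2018}, arXiv:1711.04263.

\bibitem{Sullivan} D.~Sullivan, Infinitesimal computations in topology, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} \textbf{47} (1977), 269--331.

\bibitem{Taubes} C.~H.~Taubes, Counting pseudo-holomorphic submanifolds in dimension 4, \emph{J. Differential Geom.} \textbf{44} (1996), 818--893.

\bibitem{Wendl} C.~Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\bibitem{Whitney} H.~Whitney, On singularities of mappings of Euclidean spaces. I. Mappings of the plane into the plane, \emph{Ann. of Math.} \textbf{62} (1955), 374--410.

\bibitem{Yorke} J.~A.~Yorke, Periods of periodic solutions and the Lipschitz constant, \emph{Proc. Amer. Math. Soc.} \textbf{22} (1969), 509--512.

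\end{thebibliography}

\end{document}
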